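\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\one}{\mathbf{1}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{lemme}{Lemma}[section]

\title[Beyond the critical exponent]{The Br\'ezis-Nirenberg problem beyond the critical exponent on arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Om$ be a bounded open subset of $\R^n$, $n\ge3$. We study bounded solutions of
\[
-\Delta u-\lambda u=|u|^{p-1}u \ \text{ in }\Om,\qquad u=0\ \text{ on }\partial\Om,
\]
for $p\ge p_*=\frac{n+2}{n-2}$. We show that the Sobolev exponent is not the limit of the existence theory in the non-coercive case. If $n\ge5$ there is an interval of \emph{supercritical} exponents, depending only on $n$, for which a non-zero solution exists on every $\Om$ and for every large $\lambda$. In high dimensions this interval reaches $1+6.5\frac{\log n}{n}$, past the Joseph-Lundgren exponent. For every $n\ge3$ and every $p$ we obtain solutions for a set of $\lambda$ of positive lower density, and on three-dimensional domains of revolution for all large $\lambda$. In the critical case $n=3$, $p=5$, we prove that least-energy solutions below the Sobolev threshold exist for at least half of all $\lambda$, and for more than $5/8$ of them if $\Om$ is smooth. The proofs combine a truncation with weights that live at the scale of the wavelength. They use no information on the spacing or the multiplicity of the eigenvalues.
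\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the results}

\subsection{Critical and supercritical solutions in the non-coercive case}
Let $\Om\subset\R^n$, $n\ge3$, be a non-empty bounded open set, and let $\rho(\Om)$ be the radius of the largest open ball it contains. We write $\Lambda_1<\Lambda_2<\cdots$ for the distinct Dirichlet eigenvalues of $-\Delta$ in $\Om$, and $S$ for the best constant in $S\|u\|_{2^*}^2\le\|\nabla u\|_2^2$, where $2^*=\frac{2n}{n-2}$. For $p>1$ we set
\[
p_*=2^*-1,\qquad a=\frac{p+1}{p-1},
\]
so that $p>p_*$ if and only if $a<\frac n2$. This paper is about the problem
\begin{equation}\label{BN}
\left\{\begin{aligned}-\Delta u-\lambda u&=|u|^{p-1}u&&\text{in }\Om,\\ u&=0&&\text{on }\partial\Om,\end{aligned}\right.
\end{equation}
with $\lambda>0$. A \emph{bounded solution} is a weak solution in $H^1_0(\Om)\cap L^\infty(\Om)$. It belongs to $C^2(\Om)$, and to $C^2(\overline\Om)$ if $\Om$ is smooth.

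For $p<p_*$ a non-zero solution exists for every $\lambda$, see \cite{Rab}. The case $p=p_*$ is the problem of Br\'ezis and Nirenberg \cite{BN}. Capozzi, Fortunato and Palmieri \cite{CFP} solved it for every $\lambda>0$ if $n\ge5$, and away from the spectrum if $n=4$. Least-energy solutions in these cases are in \cite{SWW}, and the eigenvalues in dimension $4$ are treated in \cite{HLWW}. When $n=3$, Druet \cite{Druet} characterised the $\lambda<\Lambda_1$ for which minimisers exist by the sign of the mass of the Green's function. Cheikh Ali and Premoselli \cite{CP} showed that a positive mass also produces least-energy solutions for $\lambda>\Lambda_1$, and that this happens in a left neighbourhood of each eigenvalue. Bubbling solutions in dimension $3$ are constructed in \cite{LVWW,SWY}.

Much less is known when $p>p_*$. If $\Om$ is smooth and star-shaped, Pohozaev's identity shows that a non-zero bounded solution can only exist if
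\begin{equation}\label{poho}
\lambda\ge\Big(1-\frac{2a}{n}\Big)\Lambda_1.
\end{equation}
It gives no obstruction for large $\lambda$. The available existence results concern radial solutions in a ball \cite{BuN,DF,GW,MP}, special geometries such as perforated or annular domains \cite{CM,dPW}, or the limit $p\to p_*$ with $\lambda$ bounded \cite{dPDM}. For a fixed $p>p_*$ and a general $\Om$, bifurcation theory \cite[Chapter 11]{Rab} gives solutions for $\lambda$ close to the eigenvalues, with no control on how much of a spectral gap they cover. We know of no published result that gives all large $\lambda$, or even a positive proportion of them, on a general domain.

Our first result carries the theorem of \cite{CFP} across the critical exponent, uniformly in $\lambda$ and in $\Om$.

\begin{theo}\label{th:5}
Let $n\ge5$ and $\delta>0$. There exist $\bar p>p_*$ and $C>0$, depending only on $n$ and $\delta$, with the following property. For every $p\in[p_*,\bar p]$, every bounded open set $\Om\subset\R^n$ and \emph{every} $\lambda\ge\delta^2\rho(\Om)^{-2}$, problem \eqref{BN} has a non-zero bounded solution $u$, and
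\[
\|u\|_\infty^{p-1}\le C\lambda,\qquad\int_\Om|u|^{p+1}dx\le C\lambda^{a-\frac n2}.
\]
\end{theo}

The eigenvalues are included. By \eqref{poho}, the dependence of $\bar p$ on $\delta$ cannot be removed. We do not compute $\bar p$, but in high dimensions we obtain an explicit range that is far from a perturbation of the critical case.

\begin{theo}\label{th:high}
Let $0<\gamma<\frac{2}{1-\log2}=6.51\ldots$ and $\eta>0$. There exists $n_0=n_0(\gamma,\eta)$ such that the following holds for $n\ge n_0$. If $\Om\subset\R^n$ is any bounded open set,
\[
1<p\le1+\gamma\,\frac{\log n}{n}\qquad\text{and}\qquad\lambda\ge(1+\eta)\frac{n^2}{4\rho(\Om)^2},
\]
then \eqref{BN} has a non-zero bounded solution, with $\|u\|_\infty^{p-1}\le\eta\lambda$.
\end{theo}

Both $p_*$ and the Joseph-Lundgren exponent $1+\frac{4}{n-4-2\sqrt{n-1}}$ of \cite{JL} are equal to $1+\frac{4+o(1)}{n}$. Theorem \ref{th:high} therefore enlarges the range of $p-1$ by a factor that tends to infinity with $n$. On a ball $\Lambda_1=(1+o(1))\frac{n^2}{4\rho^2}$, so \eqref{poho} shows that the lower bound on $\lambda$ is asymptotically optimal for $p=1+\gamma\frac{\log n}{n}$.

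We next allow any dimension and any exponent. The \emph{lower density} of an open set $G\subset(0,+\infty)$ is $\liminf_{L\to+\infty}L^{-1}|G\cap(0,L)|$. We say that a property holds \emph{with lower density at least $d$} if it holds for all $\lambda$ in an open set whose lower density is at least $d$.

\begin{theo}\label{th:dens}
For every $n\ge3$ and $p>1$ there is $d(n,p)>0$ such that, on every bounded open set $\Om\subset\R^n$, problem \eqref{BN} has a non-zero bounded solution with lower density at least $d(n,p)$. These constants can be chosen so that
\[
\lim_{p\downarrow5}d(3,p)=\frac12,\qquad\lim_{p\downarrow3}d(4,p)=1.
\]
\end{theo}

The same method applies to the least-energy solutions of \cite{CP}. For $n=3$ and $p=5$, let $\mathcal E_\lambda(\Om)$ be the infimum of $\int_\Om u^6dx$ over all non-zero solutions $u\in H^1_0(\Om)$ of \eqref{BN}. By \cite{CFS,CP}, $\mathcal E_\lambda(\Om)$ is attained and smaller than $S^{3/2}$ in an interval to the left of each eigenvalue. The lower bound on its length coming from \cite{CFS} does not grow with $\lambda$, while Weyl's law allows spectral gaps of length up to order $\sqrt\lambda$. These intervals could thus a priori have density zero. This never happens.

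\begin{theo}\label{th:3}
Let $n=3$, $p=5$, and let $\Om$ be any bounded open set. Then $\mathcal E_\lambda(\Om)$ is attained and smaller than $S^{3/2}$ with lower density at least $\frac12$. If $\Om$ is of class $C^1$ near one of its boundary points, this holds with a lower density greater than $\frac58$.
\end{theo}

Finally, in dimension $3$ one axis of symmetry is enough to reach all exponents and all large $\lambda$. This covers the ball.

\begin{theo}\label{th:rev}
Let $\Om\subset\R^3$ be a bounded open set which is invariant under the rotations about an axis, and let $p>1$. Then \eqref{BN} has a non-zero bounded solution for every sufficiently large $\lambda$.
\end{theo}

We do not prove existence for all $p$ and all large $\lambda$ on a general domain. In particular, for $n=3,4$ and without symmetry, our supercritical results are only density statements.

\subsection{Strategy of proof}
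Setting $u(x)=\lambda^{\frac1{p-1}}v(\sqrt\lambda x)$ and $D=\sqrt\lambda\,\Om$ turns \eqref{BN} into
\begin{equation}\label{H}
-\Delta v-v=|v|^{p-1}v,\qquad v\in H^1_0(D).
\end{equation}
We replace $|v|^{p-1}$ by $V=\min(|v|^{p-1},A)$. Truncation is a classical device for supercritical problems, see for instance \cite{CY}, but it is normally used when the supercritical term has a small coefficient. Here there is no such coefficient, the Morse index is unbounded, and the position of $1$ in the spectrum of $D$ is unknown.

We borrow from \cite{CP} the idea of measuring the energy by weights. We call $W\ge0$ admissible if, roughly speaking, subtracting $W$ from $-\Delta-1$ pushes one more eigenvalue down to zero. Such a weight gives a solution of the truncated equation with $\int V^a\le\int W^a$. On the other hand, a solution that reaches the truncation level must spend a definite amount of $\int V^a$. It is therefore enough to find a weight that costs less than this amount.

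We build weights in two ways. The first uses compactly supported functions $w$ for which $-\Delta w-w$ is small. The resulting weights are admissible in \emph{every} $D$ that contains their support, whatever its spectrum, and they lead to Theorems \ref{th:5} and \ref{th:high}. The second prescribes $f=-\Delta w-w$ and uses the fact that, as $\lambda$ varies, the quadratic form of the resolvent at $f$ follows a Cauchy law that does not depend on $\Om$. This property of Herglotz functions goes back to Boole; see Aizenman and Warzel \cite{AW} for its role in spectral theory. It leads to Theorems \ref{th:dens} and \ref{th:3}.

\subsection{Structure of the paper}
Section \ref{s:weights} defines admissible weights and solves the truncated equation. Section \ref{s:trunc} gives two criteria for removing the truncation. Sections \ref{s:local} and \ref{s:cauchy} contain the two constructions of weights, and the theorems are proved in Section \ref{s:proofs}. Appendix \ref{app} contains a mean value inequality with an explicit constant.

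Throughout, $B_r$ is the ball of radius $r$ centred at $0$, functions in $H^1_0$ are extended by zero, and
\[
m=\frac{n-1}{2},\qquad s_*=\frac{2n}{n+2},\qquad U(x)=\Big(1+\frac{|x|^2}{n(n-2)}\Big)^{-\frac{n-2}{2}}.
\]
Recall that $-\Delta U=U^{p_*}$ and $\int_{\R^n}U^{2^*}=S^{n/2}$. We denote by $j(|x|)$ the smooth radial solution of $\Delta j+j=0$ in $\R^n$ with $j(0)=1$.

\section{Admissible weights and their properties}\label{s:weights}

Let $D\subset\R^n$ be a bounded open set and let $Q(v)=\int_D(|\nabla v|^2-v^2)\,dx$. We split $H^1_0(D)=E^-\oplus E^+$, where $E^-$ is the finite-dimensional space spanned by the Dirichlet eigenfunctions with eigenvalue at most $1$, and $E^+$ is its orthogonal complement. Thus $Q\le0$ on $E^-$ and $Q$ is coercive on $E^+$.

\begin{defi}
A nonnegative function $W\in L^\infty(D)$ is \emph{admissible in $D$} if there is $w\in H^1_0(D)\setminus E^-$ such that
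\[
Q(v)\le\int_DWv^2dx\qquad\text{for all }v\in E^-\oplus\R w.
\]
\end{defi}

All our weights come from the next lemma. It is a primal version of the dual variational principle used for Helmholtz equations in \cite{EW}, and it does not require $-\Delta-1$ to be invertible.

\begin{lemme}\label{l:weight}
Let $w\in H^1_0(D)$ be such that $f=-\Delta w-w\in L^\infty(D)$ and $\int_Dfw\ge t>0$. For every $s\in(1,2]$ the weight
\begin{equation}\label{defW}
W=t^{-1}\|f\|_s^s\,|f|^{2-s}
\end{equation}
is admissible in $D$, with the convention $|f|^0=\one_{\{f\ne0\}}$. If $s=s_*$, then $\|W\|_{n/2}=t^{-1}\|f\|_{s_*}^2$.
\end{lemme}

\begin{proof}
Let $b=Q(w)=\int fw$. Since $b>0$ we have $w\notin E^-$. If $v=v^-+\tau w$ with $v^-\in E^-$, then
\[
Q(v)=Q(v^-)+2\tau\int fv^-+\tau^2b\le2\tau\int fv-\tau^2b\le\frac1b\Big(\int fv\Big)^2.
\]
By the Cauchy-Schwarz inequality, $(\int fv)^2\le\|f\|_s^s\int|f|^{2-s}v^2$. The last assertion follows from $(2-s_*)\frac n2=s_*$.
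\end{proof}

\begin{prop}\label{p:trunc}
Let $p>1$, let $W$ be admissible in $D$, and let $A>\|W\|_\infty$ be such that $1+A$ is not a Dirichlet eigenvalue of $D$. There exists $v\in H^1_0(D)\setminus\{0\}$ such that
\begin{equation}\label{T}
-\Delta v-v=Vv,\qquad V=\min(|v|^{p-1},A),\qquad\int_DV^adx\le\int_DW^adx.
\end{equation}
\end{prop}

\begin{proof}
For $\tau\in\R$ let
\begin{equation}\label{defF}
F(\tau)=\max_{0\le\kappa\le A}\Big(\frac{\kappa\tau^2}{2}-\frac{\kappa^a}{2a}\Big).
\end{equation}
The maximum is reached at $\kappa=\min(|\tau|^{p-1},A)$, and $F'(\tau)=\min(|\tau|^{p-1},A)\tau$. The functional $J(v)=\frac12Q(v)-\int_DF(v)$ is of class $C^1$ on $H^1_0(D)$. Its critical points solve the equation in \eqref{T}, hence satisfy $Q(v)=\int Vv^2$ and
\begin{equation}\label{level}
J(v)=\frac1{2a}\int_DV^adx.
\end{equation}

The function $F'(\tau)-A\tau$ is bounded and $-\Delta-1-A$ is invertible, so Palais-Smale sequences are bounded. Since $H^1_0(D)\subset L^2(D)$ is compact, $J$ satisfies the Palais-Smale condition.

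We have $0\le F(\tau)\le C|\tau|^r$ with $r=\min(p+1,2^*)>2$. Thus $J\le0$ on $E^-$, and $J$ has a positive lower bound on a small sphere of $E^+$. Choosing $\kappa=W(x)$ and then $\kappa=A$ in \eqref{defF} gives, for $v\in E^-\oplus\R w$,
\[
J(v)\le\frac1{2a}\int_DW^adx\qquad\text{and}\qquad J(v)\le-\frac{A-\|W\|_\infty}{2}\|v\|_2^2+\frac{A^a|D|}{2a}.
\]
In particular $J\to-\infty$ at infinity in this finite-dimensional space, which equals $E^-\oplus\R e$ for some $e\in E^+\setminus\{0\}$. These are the hypotheses of the linking theorem \cite[Theorem 5.3]{Rab}. It gives a critical point $v$ with $0<J(v)\le\sup_{E^-\oplus\R e}J$, and \eqref{level} concludes the proof.
\end{proof}

\section{Removing the truncation}\label{s:trunc}

The function $v$ in \eqref{T} is bounded, by Lemma \ref{l:mean}, and it solves \eqref{H} as soon as $\|v\|_\infty^{p-1}\le A$. In the opposite case the definition of $V$ gives
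\begin{equation}\label{lowerV}
V\ge A\Big(\frac{|v|}{\|v\|_\infty}\Big)^{p-1}.
\end{equation}
We rule this out in two situations. The first criterion is valid for every $p$. Let
\[
\Theta(n,p,A)=A^a(1+A)^{-\frac n2}\,|B_m|\Big(\frac2e\Big)^{m(p+1)}.
\]

\begin{prop}\label{p:crit1}
Let $p>1$ and $A>0$. If $D$ has an admissible weight with $\|W\|_\infty<A$ and $\int_DW^a<\Theta(n,p,A)$, then \eqref{H} has a non-zero solution with $\|v\|_\infty^{p-1}\le A$.
\end{prop}

\begin{proof}
Both inequalities are strict, so we may decrease $A$ slightly and assume that $1+A$ is not an eigenvalue. Let $v$ be as in \eqref{T}. If $\|v\|_\infty^{p-1}>A$, then \eqref{lowerV} and Lemma \ref{l:mean} with $\kappa^2=1+A$ give
\[
\int_DV^adx\ge A^a\|v\|_\infty^{-p-1}\int_D|v|^{p+1}dx\ge\Theta(n,p,A),
\]
which contradicts \eqref{T}.
\end{proof}

Near the critical exponent the threshold is given by the Sobolev constant. What matters in the next statement is that the constants do not depend on $D$.

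\begin{prop}\label{p:crit2}
Let $\theta\in(0,1)$ and $L\ge1$. There exist $\bar p>p_*$ and $C>0$, depending only on $n,\theta,L$, such that the following holds for $p\in[p_*,\bar p]$. If $D$ has an admissible weight with
\[
\|W\|_{n/2}\le\theta S,\qquad\|W\|_\infty\le L,\qquad|\{W\neq0\}|\le L,
\]
then \eqref{H} has a non-zero solution with $\|v\|_\infty^{p-1}\le C$ and $\int_D|v|^{p+1}\le\int_DW^a$.
\end{prop}

\begin{proof}
Let $\theta'=\frac{1+\theta}{2}$, and let $\ve>0$ be a small number depending only on $n$ and $\theta$, to be fixed below. Balls have zero $n$-capacity in $\R^n$, so there is $\chi\in C^\infty_c(\R^n)$ with $\chi=1$ on $B_m$ and $\|\nabla\chi\|_n\le\ve$. Fix $A_0>L$ with $\|\chi\|_n^2\le\ve^2A_0$, and pick $A\in[A_0,A_0+1]$ such that $1+A$ is not an eigenvalue of $D$.

As $p\downarrow p_*$ we have $a\uparrow\frac n2$, and $\kappa^a\to\kappa^{n/2}$ uniformly on $[0,L]$. Hence, for $p$ close to $p_*$ in terms of $n,\theta,L$ only,
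\begin{equation}\label{Ibound}
A^{\frac n2-a}\int_DW^adx\le(\theta'S)^{\frac n2}.
\end{equation}
Let $v$ be as in \eqref{T} and suppose that $\|v\|_\infty^{p-1}>A$. Choose $x_0\in D$ with $|v(x_0)|\ge\frac12\|v\|_\infty$ and set
\[
z(y)=\frac{v(x_0+y/\sqrt A)}{\|v\|_\infty},\qquad P(y)=\frac{V(x_0+y/\sqrt A)}{A}.
\]
Then $-\Delta z=(A^{-1}+P)z$ in the rescaled domain, and $|z|^{p-1}\le P\le1$ by \eqref{lowerV}. By \eqref{T} and \eqref{Ibound} we have $\int P^a\le(\theta'S)^{n/2}$. Since $a\le\frac n2$, it follows that
\begin{equation}\label{zbounds}
\|P\|_{n/2}\le\theta'S,\qquad\int|z|^{p+1}dy\le S^{\frac n2}.
\end{equation}
Lemma \ref{l:mean} with $\kappa^2=2$ gives $\|\chi z\|_{2^*}\ge c_n$, where $c_n>0$ depends only on $n$. Testing the equation with $\chi^2z$ yields
\[
\int|\nabla(\chi z)|^2=\int P(\chi z)^2+\int\big(|\nabla\chi|^2+A^{-1}\chi^2\big)z^2.
\]
Let $K=\operatorname{supp}\chi$. The Sobolev and H\"older inequalities and \eqref{zbounds} now show that
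\[
(1-\theta')Sc_n^2\le2\ve^2\|z\|^2_{L^{2^*}(K)}\le2\ve^2\,|K|^{\frac2{2^*}-\frac2{p+1}}\,S^{\frac n{p+1}}.
\]
The right-hand side tends to $2\ve^2S^{\frac{n-2}2}$ as $p\downarrow p_*$. We fix $\ve$ so that this limit is half of the left-hand side, and we obtain a contradiction for $p$ close enough to $p_*$. Therefore $\|v\|_\infty^{p-1}\le A\le A_0+1$ and $V^a=|v|^{p+1}$.
\end{proof}

\section{Weights that do not depend on the domain}\label{s:local}

Suppose that $w\in C^{1,1}(\R^n)$ vanishes outside a ball $B$ and that $Q(w)>0$. Then Lemma \ref{l:weight} gives one and the same admissible weight in every bounded open set containing $B$. We make two choices of $w$.

The first is a truncated bubble. The dimension enters through the inequality $\frac{n(n-2)}{n+2}>2$, as it does in the resonant case of the critical problem \cite{CFP,SWW}.

\begin{lemme}\label{l:bubble}
Let $n\ge5$ and $\delta>0$. There is a bounded weight $W$, vanishing outside $B_\delta$ and with $\|W\|_{n/2}<S$, which is admissible in every bounded open set $D\supset B_\delta$.
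\end{lemme}

\begin{proof}
Write $s=s_*$. By Lemma \ref{l:weight} it suffices to find $w\in C^\infty_c(B_\delta)$ with $\|{-\Delta w}-w\|_s^2<S\,Q(w)$. Let $\chi\in C^\infty_c(B_\delta)$ satisfy $0\le\chi\le1$ and $\chi=1$ on $B_{\delta/2}$. Set $w_\ve(y)=\chi(\ve y)U(y)$ and $w(x)=\ve^{-\frac{n-2}2}w_\ve(x/\ve)$. By scaling, $Q(w)=\int f_\ve w_\ve$ and $\|{-\Delta w}-w\|_s=\|f_\ve\|_s$, where
\[
f_\ve=-\Delta w_\ve-\ve^2w_\ve=U^{p_*}-\ve^2w_\ve+e_\ve.
\]
The error $e_\ve$ vanishes for $|y|\le\frac{\delta}{2\ve}$, and $|e_\ve|\le C\ve^{-2}|y|^{-n-2}$ elsewhere. Since $(n+2)s=2n$, we find
\begin{gather*}
\int U|e_\ve|=O(\ve^{n-2}),\qquad\int|e_\ve|^s=O(\ve^{n-2s}),\\
\int|\ve^2w_\ve|^s=O\big(\ve^{2s}|\log\ve|+\ve^{n-2s}\big).
\end{gather*}
All three are $o(\ve^2)$, because $s>1$ and $n-2s=\frac{n(n-2)}{n+2}>2$ for $n\ge5$.

Let $E=S^{n/2}$ and $b=E^{-1}\int U^2\in(0,+\infty)$. We use the inequality $|x+y|^s\le x^s+sx^{s-1}y+C|y|^s$, valid for $x\ge0$ and $y\in\R$ since $1<s\le2$, with $x=U^{p_*}$. As $x^{s-1}=U$, we obtain
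\[
\|f_\ve\|_s^s\le E\big(1-sb\ve^2+o(\ve^2)\big),\qquad\int f_\ve w_\ve=E\big(1-b\ve^2+o(\ve^2)\big).
\]
Since $E^{\frac2s-1}=S$, this gives $\|f_\ve\|_s^2\big/\int f_\ve w_\ve\le S(1-b\ve^2+o(\ve^2))<S$ for small $\ve$.
\end{proof}

The second choice is the difference of two radial eigenfunctions of a ball with the same Cauchy data, in the manner of an interior transmission eigenfunction. In high dimensions their eigenvalues can be taken very close to each other.

\begin{lemme}\label{l:bessel}
For every $\theta>0$ there is $C_\theta$ such that, for all $n\ge3$, there exist $0<R\le(1+\theta)m+C_\theta$ and $0<g\le C_\theta/n$ for which $g\one_{B_R}$ is admissible in every bounded open set $D\supset B_R$.
\end{lemme}

\begin{proof}
The function $y=r^mj(r)$ solves $y''+\big(1-\frac{m(m-1)}{r^2}\big)y=0$. For $r\ge(1+\theta)m$ the coefficient is at least $\omega^2=1-(1+\theta)^{-2}$. By Sturm's comparison theorem, $j$ has two zeros $R<R'$ in $[(1+\theta)m,(1+\theta)m+3\pi/\omega]$, and they are simple. Let $g=(R'/R)^2-1$, so that $g\le C_\theta/n$.

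The functions $\vp_1=j(|x|)$ and $\vp_2=j(R'|x|/R)$ are Dirichlet eigenfunctions of $B_R$, with eigenvalues $1$ and $1+g$. In particular they are orthogonal in $L^2(B_R)$. Choose $c$ such that $\vp_2-c\vp_1$ has zero normal derivative on $\partial B_R$. Then $w=(\vp_2-c\vp_1)\one_{B_R}$ belongs to $C^{1,1}(\R^n)\cap H^1_0(B_R)$, and
\[
f=-\Delta w-w=g\vp_2\one_{B_R},\qquad\int fw=g\int_{B_R}\vp_2^2=g^{-1}\|f\|_2^2.
\]
Lemma \ref{l:weight} with $s=2$ and $t=\int fw$ gives the weight $g\one_{B_R}$.
\end{proof}

\section{The resolvent at high frequency}\label{s:cauchy}

In this section $D_\mu=\sqrt\mu\,\Om$, and we consider two situations:
\begin{itemize}
\item[(I)] $0\in\Om$, and $D_\infty=\R^n$;
\item[(II)] $0\in\partial\Om$, $\Om$ is of class $C^1$ near $0$ with inner normal $e_n$, and $D_\infty=\{x_n>0\}$.
\end{itemize}
Let $f\ne0$ be real, bounded and compactly supported in $D_\infty$. For $\mu$ large or infinite, and $z$ outside the Dirichlet spectrum of $D_\mu$, we set
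\[
\Phi_\mu(z)=\int f\,(-\Delta_{D_\mu}-z)^{-1}f\,dx.
\]
As $z\to1$ with $\operatorname{Im}z>0$, the kernel of $(-\Delta_{\R^n}-z)^{-1}$ converges in $L^1_{loc}$ to the outgoing fundamental solution
\[
\mathcal R(x)=\frac i4(2\pi|x|)^{-\frac{n-2}2}H^{(1)}_{\frac{n-2}2}(|x|),
\]
whose imaginary part is a positive multiple of $j(|x|)$. Consequently $\Phi_\infty(z)$ tends to
\begin{equation}\label{ab}
\alpha+i\beta=\iint\mathcal G(x,y)f(x)f(y)\,dx\,dy.
\end{equation}
Here $\mathcal G(x,y)=\mathcal R(x-y)$ in case (I), and $\mathcal G(x,y)=\mathcal R(x-y)-\mathcal R(x-\bar y)$ in case (II), where $\bar y$ is the mirror image of $y$ in $\{x_n=0\}$.

\begin{prop}\label{p:cauchy}
Assume that $\beta>0$. Let $t>0$ and $s\in(1,2]$, and define $W$ by \eqref{defW}. There is an open set $G\subset(0,+\infty)\setminus\{\Lambda_i\}_{i\ge1}$, of lower density at least
\begin{equation}\label{defd}
d=\frac12+\frac1\pi\arctan\frac{\alpha-t}{\beta},
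\end{equation}
such that for each $\lambda\in G$ one of the weights $W_z=z^{-1}W(\cdot/\sqrt z)$, $1<z<2$, is admissible in $D_\lambda$.
\end{prop}

For $1<z<2$ these weights satisfy
\begin{equation}\label{Wz}
\begin{gathered}
\|W_z\|_\infty\le\|W\|_\infty,\qquad\|W_z\|_{n/2}=\|W\|_{n/2},\\
\int W_z^a\le2^{\frac n2}\int W^a,\qquad|\{W_z\ne0\}|\le2^{\frac n2}|\{W\ne0\}|.
\end{gathered}
\end{equation}

\begin{proof}
\textbf{Step 1.} We claim that $\Phi_\mu(z)\to\Phi_\infty(z)$ as $\mu\to+\infty$, for $\operatorname{Im}z>0$. The functions $(-\Delta_{D_\mu}-z)^{-1}f$ have $L^2$ norm at most $\|f\|_2/\operatorname{Im}z$, so by the equation they are bounded in $H^1(\R^n)$. Every compact subset of $D_\infty$ is eventually contained in $D_\mu$, and every compact subset of $\R^n\setminus\overline{D_\infty}$ is eventually disjoint from it. Any weak limit therefore lies in $H^1_0(D_\infty)$ and solves $-\Delta w-zw=f$ there. This solution is unique, and the claim follows since $f$ has compact support.

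\textbf{Step 2.} Each $\Phi_\mu$ maps the upper half-plane to itself. Hence
\[
h_\mu=1-\frac1\pi\arg(\Phi_\mu-t)
\]
is harmonic there, with values in $(0,1)$. For finite $\mu$ the function $\Phi_\mu$ is meromorphic, non-constant and real on the real axis. Let $X_\mu$ be the open set of real $z$ outside the spectrum of $D_\mu$ at which $\Phi_\mu(z)>t$. Away from a discrete set, the boundary values of $h_\mu$ are $\one_{X_\mu}$. Thus $h_\mu$ is the Poisson integral of $\one_{X_\mu}$.

By Step 1, any weak-$*$ limit of $\one_{X_\mu}$ in $L^\infty(\R)$ has Poisson integral $h_\infty$. So $\one_{X_\mu}$ converges weakly-$*$ to the boundary function of $h_\infty$. Moreover $h_\infty(z)\to d$ as $z\to1$. Given $\ve>0$, there is therefore $\delta\in(0,1)$ such that
\begin{equation}\label{window}
|X_\mu\cap(1,1+\delta)|\ge(d-\ve)\delta\qquad\text{for all large }\mu.
\end{equation}

\textbf{Step 3.} Fix $\mu_0$ such that $\operatorname{supp}f\subset D_\mu$ for $\mu\ge\mu_0$, and let
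\[
G=\{\mu z:\ \mu\ge\mu_0,\ z\in X_\mu\cap(1,2)\}.
\]
This set is open and contains no eigenvalue of $\Om$. By \eqref{window} it fills a proportion at least $d-\ve$ of every interval $(\mu,(1+\delta)\mu)$ with $\mu$ large. Summing over $\mu=(1+\delta)^{-k}L$, $k\ge1$, and letting $L\to+\infty$ and then $\ve\to0$, we see that $G$ has lower density at least $d$.

Let $\lambda=\mu z\in G$ and $w=(-\Delta_{D_\mu}-z)^{-1}f$. The function $\tilde w=w(\cdot/\sqrt z)\in H^1_0(D_\lambda)$ satisfies
\[
-\Delta\tilde w-\tilde w=\tilde f:=z^{-1}f(\cdot/\sqrt z),\qquad\int\tilde f\tilde w=z^{\frac n2-1}\Phi_\mu(z)>z^{\frac n2-1}t.
\]
The weight that Lemma \ref{l:weight} associates with $\tilde f$ and $z^{\frac n2-1}t$ is exactly $W_z$.
\end{proof}

We now evaluate \eqref{defd} for bubbles in dimensions $3$ and $4$.

\begin{lemme}\label{l:34}
Let $s=s_*$, $t=S^{n/2}$ and $\eta>0$. In each of the following cases one can choose $f$, independently of $\Om$, so that $\beta>0$, $\|W\|_{n/2}<S$ and:
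\begin{enumerate}
\item $d\ge\frac12-\eta$, if $n=3$ in case {\rm(I)};
\item $d>\frac58$, if $n=3$ in case {\rm(II)};
\item $d\ge1-\eta$, if $n=4$ in case {\rm(I)}.
\end{enumerate}
\end{lemme}

\begin{proof}
Let $B\subset D_\infty$ be a closed ball with centre $x_1$. Set $U_\ve=\ve^{-\frac{n-2}2}U(\frac{\cdot-x_1}{\ve})$ and $f=U_\ve^{p_*}\one_B$. Since $\|f\|_s^s=\int_BU_\ve^{2^*}<S^{n/2}$, we have $\|W\|_{n/2}=t^{-1}\|f\|_s^2<S$.

Write $\mathcal G(x,y)=\Gamma(x-y)+H(x,y)$, where $\Gamma$ is the fundamental solution of $-\Delta$. Since $\Gamma*U_\ve^{p_*}=U_\ve$ and $\Gamma>0$,
\[
\iint\Gamma(x-y)f(x)f(y)\ge S^{\frac n2}-2\int_{\R^n\setminus B}U_\ve^{2^*}=t-O(\ve^n).
\]
Let $\sigma=\int f$. Then $\sigma^2\ge c\ve^{n-2}$, and the probability measures $\nu_\ve=\sigma^{-1}f\,dx$ converge weakly to $\delta_{x_1}$ as $\ve\to0$. By \eqref{ab},
\[
\frac{\alpha-t}{\sigma^2}\ge\iint\operatorname{Re}H\,d\nu_\ve\,d\nu_\ve-O(\ve^2),\qquad\frac{\beta}{\sigma^2}\to\operatorname{Im}H(x_1,x_1).
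\]

If $n=3$, then $\mathcal R(x)=\frac{e^{i|x|}}{4\pi|x|}$ and $H$ is continuous on $B\times B$. In case (I) we have $H(x_1,x_1)=\frac{i}{4\pi}$, so $\liminf_{\ve\to0}\frac{\alpha-t}{\beta}\ge0$. This proves (1). In case (II) we take $x_1=\frac\tau2e_3$ with $\tau=\frac{3\pi}4$. Then $4\pi H(x_1,x_1)=i-e^{i\tau}/\tau$, and
\[
\liminf_{\ve\to0}\frac{\alpha-t}{\beta}\ge\frac{-\cos\tau}{\tau-\sin\tau}=0.428\ldots>\sqrt2-1=\tan\frac\pi8.
\]
This proves (2).

If $n=4$, then $\mathcal R(x)=\Gamma(x)+\frac1{8\pi^2}\log\frac1{|x|}+O(1)$ as $x\to0$. Thus $\operatorname{Re}H$ is bounded below on $B\times B$ and tends to $+\infty$ at the diagonal, while $\operatorname{Im}H$ is continuous and positive on the diagonal. Hence $\frac{\alpha-t}{\beta}\to+\infty$, which proves (3).
\end{proof}

\section{Proof of the main results}\label{s:proofs}

If $v$ solves \eqref{H} in $D=\sqrt\lambda\,\Om$, the corresponding solution $u$ of \eqref{BN} satisfies
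\begin{equation}\label{scale}
\|u\|_\infty^{p-1}=\lambda\|v\|_\infty^{p-1},\qquad\int_\Om|u|^{p+1}dx=\lambda^{a-\frac n2}\int_D|v|^{p+1}dx.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:5}]
After a translation, the assumption on $\lambda$ means that $D\supset B_\delta$. The weight of Lemma \ref{l:bubble} is then admissible in $D$. It depends only on $n$ and $\delta$, so it satisfies the hypotheses of Proposition \ref{p:crit2} with $\theta$ and $L$ depending only on $n$ and $\delta$. We conclude with \eqref{scale}.
\end{proof}

For $p=p_*$ this proof also shows that, when $n\ge5$, the least energy stays below $S^{n/2}$ by a margin that is uniform in $\Om$ and in $\lambda\ge\delta^2\rho(\Om)^{-2}$.

\begin{proof}[Proof of Theorem \ref{th:high}]
Choose $\theta\in(0,\eta)$ so small that
\begin{equation}\label{choice}
(1+\theta)^2<1+\eta,\qquad\frac32\log(1+\theta)+1-\log2<\frac2\gamma.
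\end{equation}
Let $R$ and $g$ be given by Lemma \ref{l:bessel}. For large $n$ we have $g<\theta$ and $R^2\le(1+\eta)\frac{n^2}4$. After a translation $D$ therefore contains $B_R$, and $W=g\one_{B_R}$ is admissible in $D$. By Proposition \ref{p:crit1} with $A=\theta$, it remains to check that $g^a|B_R|<\Theta(n,p,\theta)$. Taking logarithms, this reads
\[
a\log\frac\theta g>n\log\frac Rm+\frac n2\log(1+\theta)+m(p+1)(1-\log2).
\]
We have $a\ge\frac2{p-1}\ge\frac{2n}{\gamma\log n}$ and $\log\frac\theta g\ge\log n-O(1)$, so the left-hand side is at least $(\frac2\gamma-o(1))n$. Since $p+1=2+o(1)$, the right-hand side is at most
\[
\Big(\frac32\log(1+\theta)+1-\log2+o(1)\Big)n.
\]
The error terms are uniform for $p$ in the given range. By \eqref{choice}, the inequality holds for $n\ge n_0(\gamma,\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:dens}]
We translate $\Om$ so as to be in case (I). Let $f=\one_B$, where $B$ is a ball so small that $j(|x-y|)>0$ on $B\times B$. Then $\beta>0$. For $s=2$ the weight \eqref{defW} is $W=t^{-1}|B|\one_B$. Fix $t=t(n,p)$ so large that
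\[
\|W\|_\infty<1,\qquad2^{\frac n2}\int W^a<\Theta(n,p,1).
\]
By Proposition \ref{p:cauchy}, \eqref{Wz} and Proposition \ref{p:crit1}, problem \eqref{BN} has a non-zero bounded solution with lower density at least $d$. The number $d$ in \eqref{defd} is positive and depends only on $n$ and $p$.

Now let $n\in\{3,4\}$ and $\eta>0$, and take $f$ from Lemma \ref{l:34}. By \eqref{Wz}, all the weights $W_z$ satisfy the hypotheses of Proposition \ref{p:crit2} with the same $\theta$ and $L$, which depend only on $n$ and $\eta$. For $p\in[p_*,\bar p(n,\eta)]$ we thus obtain lower density at least $\frac12-\eta$ if $n=3$, and at least $1-\eta$ if $n=4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:3}]
We apply the last argument with $p=5$ and parts (1) and (2) of Lemma \ref{l:34}. In the first case we take the union of the resulting open sets over $\eta>0$. This gives an open set $G$ with the required lower density, containing no eigenvalue, such that for $\lambda\in G$ there is a non-zero solution with $\int_\Om u^6\le\|W\|_{3/2}^{3/2}<S^{3/2}$.

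It remains to show that $\mathcal E=\mathcal E_\lambda(\Om)$ is attained for $\lambda\in G$, which is standard. Let $(u_k)$ be non-zero solutions with $\int u_k^6\to\mathcal E$. Since $-\Delta-\lambda$ is invertible, $\|\nabla u_k\|_2\le C\|u_k\|_6^5$. So $(u_k)$ is bounded in $H^1_0(\Om)$, and $\mathcal E>0$ by Sobolev's inequality. Along a subsequence, $u_k$ converges weakly and almost everywhere to a solution $u$. Let $r_k=u_k-u$. The equations for $u_k$ and $u$ and the Br\'ezis-Lieb lemma give $\int r_k^6\le\mathcal E+o(1)$ and
\[
\int|\nabla r_k|^2=\int r_k^6+o(1)\le\mathcal E^{\frac23}S^{-1}\int|\nabla r_k|^2+o(1).
\]
As $\mathcal E^{2/3}<S$, we get $r_k\to0$ in $H^1_0(\Om)$, and $u$ attains $\mathcal E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:rev}]
We use cylindrical coordinates $(r,\vartheta,x_3)$ about the axis. Fix a circle $\{r=r_0,\ x_3=b\}\subset\Om$ with $r_0>0$. Let $k$ be the integer part of $r_0\sqrt\lambda$, and consider the wedge
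\[
D'=\{x\in\sqrt\lambda\,\Om:\ r>0,\ 0<\vartheta<\pi/k\}.
\]
Let $\chi\ne0$ be smooth with compact support in the unit disc of $\R^2$. For $T\ge1$ we set
\[
w=\sin(k\vartheta)\chi(\xi),\qquad\xi=\frac1T\big(r-k,\ x_3-b\sqrt\lambda\big).
\]
Keep $T$ fixed and let $\lambda\to+\infty$. Then $w\in H^1_0(D')$, and its support has volume at most $(\pi^2+o(1))T^2$. On this support $k^2/r^2=1+O(1/k)$ and $1/r=O(1/k)$, so
\[
f=-\Delta w-w=-T^{-2}\sin(k\vartheta)(\Delta\chi)(\xi)+O(1/k).
\]
It follows that
\[
\int_{D'}fw\to\frac\pi2\int_{\R^2}|\nabla\chi|^2,\qquad\int_{D'}f^2\to\frac{\pi}{2T^2}\int_{\R^2}(\Delta\chi)^2.
\]
For large $\lambda$, Lemma \ref{l:weight} with $s=2$ gives an admissible weight in $D'$ with $\|W\|_\infty\le CT^{-2}$ and $\int W^a\le10\,C^aT^{2-2a}$, where $C$ depends only on $\chi$. Since $a>1$, we can fix $T=T(p)$ so that Proposition \ref{p:crit1} applies with $A=1$. We obtain a non-zero bounded solution $v$ of \eqref{H} in $D'$ for every large $\lambda$.

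Let $\mathcal D$ be the dihedral group generated by the reflections in the planes $\vartheta=0$ and $\vartheta=\pi/k$. For a function $\vp$, write $\Pi\vp=\sum_{\sigma\in\mathcal D}(\det\sigma)\,\vp\circ\sigma$. The images of $D'$ under $\mathcal D$ are disjoint, so $\Pi v\in H^1_0(\sqrt\lambda\,\Om)$ is bounded and non-zero. If $\vp\in C^\infty_c(\sqrt\lambda\,\Om)$, then $\Pi\vp$ is smooth and vanishes on $\partial D'$, so its restriction to $D'$ lies in $H^1_0(D')$. Testing the equation for $\Pi v$ with $\vp$ amounts to testing the equation for $v$ with $\Pi\vp$. Hence $\Pi v$ solves \eqref{H} in $\sqrt\lambda\,\Om$.
\end{proof}

Two questions remain open. The first is whether Theorem \ref{th:rev} holds in every dimension and without symmetry. The second is whether, on every smooth domain of $\R^3$, the conclusion of Theorem \ref{th:3} holds for all large $\lambda$. Proposition \ref{p:cauchy} describes one test function at a time, and it cannot exclude that different test functions fail for the same values of $\lambda$.

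\appendix

\section{A mean value inequality}\label{app}

The constant $\frac2e$ in the following lemma is the source of the number $1-\log2$ in Theorem \ref{th:high}.

\begin{lemme}\label{l:mean}
Let $D\subset\R^n$ be bounded and open, let $\kappa>0$, and let $v\in H^1_0(D)$ solve $-\Delta v=hv$ with $0\le h\le\kappa^2$. Then $v$ is bounded and continuous in $D$, and for all $x\in D$ and $q\ge1$,
\[
\int_{B(x,m/\kappa)}|v|^qdy\ge\kappa^{-n}|B_m|\Big(\frac2e\Big)^{mq}|v(x)|^q.
\]
\end{lemme}

\begin{proof}
Continuity in $D$ follows from interior elliptic regularity. By scaling and Jensen's inequality it suffices to prove the inequality for $\kappa=1$ and $q=1$. This case also shows that $v$ is bounded.

For $0\le\vp\in C^\infty_c(\R^n)$ we test the equation with $\vp v(v^2+\ve^2)^{-1/2}\in H^1_0(D)$, discard the nonnegative term containing $|\nabla v|^2$, and let $\ve\to0$. This gives Kato's inequality $-\Delta|v|\le|v|$ in the sense of distributions in all of $\R^n$. Let $\psi$ be a mollification of $|v|$, and let $M(r)$ be its mean over $\partial B(x,r)$. Then
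\[
M\ge0,\qquad M(0)=\psi(x),\qquad M''+\frac{2m}{r}M'\ge-M.
\]
On $[0,m]$ define
\[
y(r)=\frac{r}{m+\sqrt{m^2-r^2}},\qquad\zeta(r)=\exp\Big(-\int_0^ry\Big).
\]
The function $y$ is increasing and satisfies $y^2-\frac{2m}{r}y+1=0$. Hence $\zeta''+\frac{2m}{r}\zeta'=-(1+y')\zeta\le-\zeta$ on $(0,m)$, and therefore
\[
\big(r^{2m}(M'\zeta-M\zeta')\big)'\ge0.
\]
The expression in brackets vanishes at $r=0$, so $M/\zeta$ is nondecreasing. Since $\int_0^my=m(1-\log2)$, we obtain
\[
M(r)\ge\psi(x)\zeta(m)=\Big(\frac2e\Big)^m\psi(x)\qquad\text{for }0\le r\le m.
\]
Integrating over $B(x,m)$ and letting $\psi\to|v|$ proves the lemma.
\end{proof}

\end{document}
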